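# A Berry–Esseen theorem for Euclidean minimal matching in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem for the length of the minimal matching of uniform random points in $[0,1]^d$, for every $d\ge3$. It holds for Poisson and for fixed sample sizes, with a logarithmic rate in the Kolmogorov distance. The rescaled variance converges to a positive limit. The proof does not require the add-one cost to stabilize. It combines odd-cut duality, a rigidity argument along alternating paths, and an Aizenman–Wehr estimate.

## 1. Introduction

For a finite multiset $X\subset\mathbb R^d$, let $\mathrm{MM}(X)$ be the least Euclidean length of a matching that covers all points of $X$ except at most one. Let $\mathcal X_n$ consist of $n$ independent uniform points in $[0,1]^d$, and let $\mathcal P_n$ be a Poisson process of intensity $n$ on $[0,1]^d$. It is classical that $\mathbb E\,\mathrm{MM}(\mathcal P_n)\sim\beta n^{1-1/d}$ with $\beta=\beta_d>0$ [Yu]. We write $d_K$ for the Kolmogorov distance and $\mathcal N$ for a standard normal variable.

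**Theorem 1.** *Let $d\ge3$. There are $\tau,c,C>0$, depending only on $d$, such that for all $n\ge2$ the variable $\mathsf L_n=\mathrm{MM}(\mathcal X_n)$ satisfies*
$$
d_K\Big(\frac{\mathsf L_n-\mathbb E\mathsf L_n}{\sqrt{\operatorname{Var}\mathsf L_n}},\mathcal N\Big)+\Big|\frac{\operatorname{Var}\mathsf L_n}{n^{1-2/d}}-\tau^2\Big|\le \frac{C}{(\log n)^{c}} .
$$
*The same holds for $\mathsf L_n=\mathrm{MM}(\mathcal P_n)$, with $\tau^2$ replaced by $\tau^2+(1-1/d)^2\beta^2$.*

### Previous results

Eichelsbacher and Thäle [ET] bound the Kolmogorov distance for a Poisson functional in terms of its add-one costs. Later developments [LPS, LPY] give rates once the effect of adding a point is known to be approximately local. Such locality is available for the minimal spanning tree. Its central limit theorem is due to Kesten and Lee [KL], and Chatterjee and Sen [CS] obtained a rate that is logarithmic for $d\ge3$. No such locality is known for the minimal matching, whose central limit theorem is listed as open in Chatterjee's ICM survey [C14, §5].

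The best previous results for matchings are the following.

* For $d=2$, Su [Su] recently proved the central limit theorem, also for the travelling salesman tour. That proof uses the fact that the boundary error of a square has the same order as the fluctuations. In a cube of side $L$ with $d\ge3$, the boundary error $L^{d-1}$ is much larger than the fluctuation scale $L^{d/2}$.
* For $d\ge3$, Talagrand [Ta] bounded the variance by $n^{1-2/d}$ up to logarithms, and Feng [Fe] removed the logarithms. Chatterjee [C19] proved fluctuation lower bounds for a class of sampling laws that does not include the uniform law.
* Central limit theorems are known for some matching models with independent weights [KR, Mo]. They do not cover the Euclidean problem.

To my knowledge, for $d\ge3$ the Gaussian limit is new even without a rate. So are the existence of the limiting variance and the positivity of $\tau$. Together with [Su], Theorem 1 gives the central limit theorem in every dimension $d\ge2$. I do not expect the logarithmic rate to be optimal.

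### The main estimate

From now on $d\ge3$, and $c,C$ denote positive constants that depend only on $d$. We rescale to $\Lambda=[0,L]^d$ with $L\ge2$, put $n=L^d$, and let $\eta$ be a unit-rate Poisson process on $\Lambda$. Configurations are identified with counting measures. Set
$$
F(X)=\mathrm{MM}(X)\ \text{ if $\#X$ is even},\qquad F(X)=\mathrm{MM}(X+\delta_0)\ \text{ if $\#X$ is odd}.
$$
Since $|F-\mathrm{MM}|\le \sqrt d\,L\le Cn^{1/3}$, and the fluctuations have order $\sqrt n$, it suffices to prove Theorem 1 for $F$.

Let $\ell\ge2$ with $L/\ell\in\mathbb N$. Divide $\Lambda$ into cubes of side $\ell$, and let $\mathcal W$ be the union of their boundaries. We use the boundary functional (see [Yu])
$$
F_\ell(X)=\min_P\Big(\operatorname{len}(P)+\sum_{x\text{ not covered by }P}\operatorname{dist}(x,\mathcal W)\Big),
$$
where $P$ ranges over partial matchings of $X$ and $\operatorname{len}$ denotes total length. Clearly $F_\ell\le F$. An edge that meets $\mathcal W$ can be deleted without increasing the cost. Hence $F_\ell(\eta)$ is a sum of $(L/\ell)^d$ i.i.d. variables, one for each cube.

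**Theorem 2.** *Uniformly in $L$ and $\ell$,*
$$\operatorname{Var}\big(F(\eta)-F_\ell(\eta)\big)\le Cn(\log\ell)^{-c}.$$

**Outline.** Section 2 reduces this bound to a bound on the gradient of $F-F_\ell$ in the positions of the points, averaged over a small Gaussian displacement. The two optimizers differ along alternating cycles. Section 3 shows that a typical box of moderate size meets essentially at most one strand of these cycles. A single strand can be switched at a cost comparable to the *diameter* of the box, rather than its surface area. Section 4 shows that so cheap a change has little effect on the averaged gradient. Section 5 deduces Theorem 1.

Several ideas have precedents. Approximation by independent cells is also the strategy of [Su]. Feng [Fe] exploits parity and the small cost of close pairs through a different Poincaré inequality. Section 3 draws on the isolation lemma [MVV] and on the opposition between rigidity and tolerance [GP]. Its conclusion resembles the single-domain-wall theorem of Newman and Stein [NS]. Section 4 adapts the argument of Aizenman and Wehr [AW]; see also [DHP].

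## 2. From gradients to variances

We use three standard facts.

**(F1)** A multigraph with straight edges whose set of odd-degree vertices is $T$ has length at least $\mathrm{MM}(T)$. Indeed, it contains edge-disjoint paths that pair up $T$.

**(F2)** Any $k$ points of $\Lambda$ lie on a closed tour of length at most $CLk^{1-1/d}$ [Yu]. The same bound therefore holds for their minimal matching.

**(F3)** (Edmonds–Johnson [EJ]; see [Sch, Ch. 29].) Let $(x_a)_{a\in V}$ be an even number of points. There are weights $w_B\ge0$, indexed by the odd subsets $B\subset V$ with $\#B\le\#V/2$, such that
$$
\sum_Bw_B=\mathrm{MM}\big((x_a)_{a\in V}\big),\qquad \sum_{B\text{ separates }a,b}w_B\le|x_a-x_b|\quad\text{for all }a,b\in V .
$$
This is the duality between $T$-joins and $T$-cuts in the complete graph with $T=V$, combined with (F1).

Call a functional $H$ *$\kappa$-regular* if, for all configurations $X$ and all $x,z\in\Lambda$,
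$$
|H(X+\delta_x)-H(X+\delta_z)|\le2|x-z|,
$$
$$
|H(X+2\delta_x)-H(X)|\le\kappa,\qquad |H(X+\delta_0)-H(X)|\le\kappa .
$$
By (F1), $F$ has these properties with Lipschitz constant $1$ and $\kappa=0$. So does $F_\ell$, which is the analogue of $F$ for the pseudometric $\min\{|x-z|,\operatorname{dist}(x,\mathcal W)+\operatorname{dist}(z,\mathcal W)\}$. Thus $G:=F-F_\ell$ is $0$-regular.

Give the points of $\eta$ independent uniform birth times in $[0,1]$, and let $\eta_t$ consist of those born by time $t$. Write
$$D_xH(X)=H(X+\delta_x)-H(X),\qquad P_\lambda H(X)=\mathbb EH(X+\eta_\lambda).$$
The martingale representation on Poisson space [LP1] states that
$$
H(X+\eta_\delta)-P_\delta H(X)=\int_0^\delta\!\!\int_\Lambda D_xP_{\delta-t}H(X+\eta_{t-})\,\hat\eta(dt,dx),\tag{1}
$$
where $\hat\eta$ is the compensated space-time process. For regular $H$ the integrand is bounded.

**Lemma 3.** *Let $H$ be $\kappa$-regular with $\kappa\le1$. For all $X$, $x\in\Lambda$, $0<\lambda\le1$ and $1/n\le\delta\le1$,*
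$$
|D_xP_\lambda H(X)|\le C\min(\lambda^{-1/d},L),\tag{2}
$$
$$
\|H(X+\eta_\delta)-P_\delta H(X)\|_4\le C\sqrt n\,\delta^{1/6}.\tag{3}
$$

*Proof.* Generate a process of intensity $\lambda$ by keeping each point of a Poisson process of intensity $2\lambda$ with probability $1/2$. If the latter process is nonempty, let $Z$ be its point nearest to $x$, and put $\varrho=|Z-x|$. Let $\omega$ be $X$ together with the kept points other than $Z$. Averaging over whether $Z$ is kept, the add-one cost at $x$ becomes
$$
\tfrac12\big[H(\omega+\delta_x)-H(\omega+\delta_Z)\big]+\tfrac12\big[H(\omega+\delta_x+\delta_Z)-H(\omega)\big].\tag{4}
$$
This has absolute value at most $2\varrho+\kappa$. If the process is empty, put $\varrho=\sqrt d\,L$; the same bound follows by moving $x$ to $0$. Since $\varrho\le\sqrt d\,L$ and $\mathbb P(\varrho>r)\le e^{-c\lambda r^d}$, we get (2).

Let $g$ be the integrand in (1). By (2), $\iint g^2\le Cn\delta^{1-2/d}$ and $g^2\le CL^2\le Cn\delta^{1-2/d}$. The Burkholder–Rosenthal inequality bounds the fourth moment of (1) by $C\,\mathbb E[(\iint g^2)^2+\iint g^4]$. As $1-2/d\ge1/3$, (3) follows. ∎

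**Lemma 4.** *Let $H$ be $\kappa$-regular with $\kappa\le1$, and suppose that $x\mapsto H(X+\delta_x)$ is $C^1$ for every $X$. Put $a(X,x)=|\nabla_xH(X+\delta_x)|$. If $\int_\Lambda\mathbb E\,a(\eta,x)\,dx\le\varepsilon n$ for some $\varepsilon\in[1/L,1]$, then*
$$\operatorname{Var}H(\eta)\le Cn(\kappa+\varepsilon^c).$$

*Proof.* Put $\theta_0=\varepsilon^{1/(2d+2)}$ and $r=\theta_0^{-1/(d+2)}\in[1,L]$. Use the preceding construction with $X$ an independent Poisson process of intensity $1-\lambda$.

On the nonempty event, $Z$ has density $2\lambda e^{-2\lambda v}$ at $z$, where $v$ is the volume of $\Lambda\cap B(x,|z-x|)$. Given $Z=z$, the configuration $\omega$ is a unit-rate process conditioned on an event of probability $e^{-\lambda v}$, namely that its intensity-$\lambda$ part avoids this ball. So the joint law of $(Z,\omega)$ is at most $2\,dz\otimes\mathrm{Law}(\eta)$. By (4),
$$
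\int_\Lambda\mathbb E|D_xP_\lambda H(\eta_{1-\lambda})|\,dx\le n\kappa+Cnr^{-1/2}\lambda^{-3/(2d)}+J_1+J_2 .
$$
Here we used $\mathbb E[\varrho;\varrho>r]\le r^{-1/2}\mathbb E\varrho^{3/2}$, and
$$
J_1=\iint_{|x-z|\le r}\mathbb E|H(\eta+\delta_x)-H(\eta+\delta_z)|\,dx\,dz,
$$
$$
J_2=\iint_{|x-z|\le r}\mathbb E|H(\eta+\delta_x+\delta_z)-H(\eta+2\delta_x)|\,dx\,dz .
$$

Integrating the gradient along segments gives $J_1\le Cr^{d+1}\varepsilon n$. The difference in $J_2$ is at most $r\int_0^1a(\eta+\delta_x,x+\theta(z-x))\,d\theta$. Since $a\le2$, the range $\theta\le\theta_0$ contributes at most $Cr^{d+1}\theta_0n$. For $\theta>\theta_0$, substitute $w=x+\theta(z-x)$ for $z$ and apply the Mecke formula in $x$. By Cauchy–Schwarz, this range contributes at most
$$
r\theta_0^{-d}\int_\Lambda\mathbb E\big[a(\eta,w)\,\eta(B(w,r))\big]dw\le Cr^{d+1}\theta_0^{-d}\sqrt\varepsilon\,n .
$$
Thus $J_1+J_2\le Cr^{d+1}\theta_0n=Cn/r$. By (1) and (2),
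$$
\operatorname{Var}H(\eta)\le C\int_0^1\lambda^{-1/d}\int_\Lambda\mathbb E|D_xP_\lambda H(\eta_{1-\lambda})|\,dx\,d\lambda\le Cn(\kappa+r^{-1/2}),
$$
because $5/(2d)<1$. ∎

## 3. How the two optimizers differ

For bounded $\ell$, Theorem 2 follows from (3). In Sections 3 and 4 we therefore assume that $\ell$ is large.

### 3.1 Set-up

Let $Y=(y_i)_{i\in I}$ be a unit-rate Poisson process on $\Lambda$, and let $\zeta_i$ be independent standard Gaussian vectors. For $0<\sigma\le1$ put
$$
z_i=y_i+\sigma\zeta_i,\qquad x_i=\psi(z_i).
$$
Here $\psi$ folds $\mathbb R^d$ onto $\Lambda$ by applying $t\mapsto\operatorname{dist}(t,2L\mathbb Z)$ to each coordinate. The reflected Gaussian kernel is symmetric, so $X=(x_i)_{i\in I}$ is again a unit-rate Poisson process. Moreover $|x_i-y_i|\le|\zeta_i|$. Given $Y$, the $x_i$ are independent, with densities at most $C\sigma^{-d}$.

Let $V=I$ if $\#I$ is even. Otherwise let $V=I\cup\{0\}$, with $x_0=0$. Define:

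* $M$, the optimal perfect matching of $V$;
* $P$, the partial matching that attains $F_\ell(X)$;
* $U\subset V$, the set of vertices not covered by $P$;
* $M'$, the union of $P$ and the optimal perfect matching of $U$.

Ties are broken by fixed orderings of the matchings of the labels. We write $M(i)$ for the partner of $i$ in $M$. The comparison of two matchings that both contain an edge $\{i,a\}$ does not involve $x_i$. This gives the following property.

**(S)** *Fix $i\in I$ and $(x_j)_{j\ne i}$. As $x_i$ varies, $M$ is determined by $M(i)$. On the event $i\notin U$, $M'$ is determined by $M'(i)$.*

At most $F_\ell(X)/\sqrt\ell$ points of $U$ are farther than $\sqrt\ell$ from $\mathcal W$. Also $\operatorname{len}(P)\le F_\ell(X)\le\operatorname{len}(M)$. Put $\Delta=\operatorname{len}(M')-\operatorname{len}(M)\ge0$. By (F2) and Jensen's inequality,
$$
\mathbb E\#U\le Cn\ell^{-1/2},\qquad \mathbb E\Delta\le CL(\mathbb E\#U)^{1-1/d}\le Cn\ell^{-1/3},\qquad\mathbb E\operatorname{len}(M')\le Cn.\tag{5}
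$$

The symmetric difference $\Gamma=M\triangle M'$ is a disjoint union of alternating cycles. Its graph distance $\operatorname{dist}_\Gamma$ is infinite between different cycles. For a set $J$ of edges of $\Gamma$ and a vertex $i$ on $\Gamma$, put
$$
A(J)=\operatorname{len}(J\cap M')-\operatorname{len}(J\cap M),\qquad g_i=|x_i-x_{M'(i)}|-|x_i-x_{M(i)}| .
$$
Since $M$ is optimal, $A$ is nonnegative on each cycle. Its values on the cycles sum to $\Delta$.

Let $m=\lceil\ell^{1/6}\rceil$. A vertex on $\Gamma$ is *short* if its cycle has at most $m$ vertices, and *long* otherwise.

### 3.2 Alternating sums

**Lemma 5.** *There are nonnegative functions $e_0,e_1$ on the edges of $\Gamma$, and $W$ on $V$, with the following properties. We write $e_j(J)$ for the sum of $e_j$ over $J$.*

1. *$e_0(\Gamma)\le2\Delta$ and $e_1(\Gamma)\le2\Delta+CL(\#V/m)^{1-1/d}$.*
2. *For every path $J$ in $\Gamma$ with endpoints $a,b$,*
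$$|A(J)|\le e_0(J)+|x_a-x_b|,\qquad |A(J)|\le e_1(J)+W(a)+W(b).$$
3. *If $a,a'$ are long and $\operatorname{dist}_\Gamma(a,a')>m$, then $W(a)\le|x_a-x_{a'}|$.*

*Proof.* Take the weights of (F3). An edge *crosses* $B$ if exactly one of its endpoints lies in $B$. Every perfect matching crosses every odd set an odd number of times.

Let $\mathcal B$ be any family of sets from (F3) that are crossed exactly once by $M$ and exactly once by $M'$. Define
$$
\rho(a,b)=\sum_{B\in\mathcal B\text{ separating }a,b}w_B,\qquad e(\{a,b\})=|x_a-x_b|-\rho(a,b)\ge0 .
$$
Let $w(\mathcal B^c)$ be the total weight of the sets outside $\mathcal B$. Then $e(M)=w(\mathcal B^c)$ and $e(M')=\Delta+w(\mathcal B^c)$, so
$$e(\Gamma)\le\Delta+2w(\mathcal B^c).$$
For a path $J$ from $a$ to $b$, each of $J\cap M$ and $J\cap M'$ crosses a given $B\in\mathcal B$ at most once. The two crossing numbers differ only if $B$ separates $a$ and $b$. Hence
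$$
|A(J)|\le e(J)+\rho(a,b).\tag{6}
$$

To define $e_0$, use the family $\mathcal B_0$ of all sets crossed once by both matchings. Every other set is crossed at least four times in total. By (F3),
$$\operatorname{len}(M)+\operatorname{len}(M')\ge2\operatorname{len}(M)+2w(\mathcal B_0^c).$$
So $w(\mathcal B_0^c)\le\Delta/2$, and the claims about $e_0$ follow.

To define $e_1$, use $\mathcal B_1=\{B\in\mathcal B_0:\#B\le m\}$, and put $W(a)=\sum_{B\in\mathcal B_1,\,B\ni a}w_B$. Then (6) gives the second inequality in part 2.

It remains to bound the weight of the large sets. Select each vertex independently with probability $1/m$. If $m<\#B\le\#V/2$, then with probability at least $(1-e^{-1})^2$ both $B$ and its complement contain a selected vertex. In that case the shortest tour through the selected vertices crosses $B$. By (F3), the length of this tour is at least the total weight of the sets it crosses. Averaging and using (F2) gives
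$$
\sum_{\#B>m}w_B\le CL(\#V/m)^{1-1/d}.
$$
This completes part 1.

For part 3, suppose that some $B\in\mathcal B_1$ contains two long vertices $a,a'$. Their cycles are too large to lie in $B$. So each of $a,a'$ lies on a maximal arc of $\Gamma$ inside $B$, and each such arc accounts for two edges crossing $B$. Only two edges of $\Gamma$ cross $B$, so the arcs coincide and $\operatorname{dist}_\Gamma(a,a')<m$. Under the hypothesis of part 3, every set counted in $W(a)$ therefore separates $a$ from $a'$. Now apply (F3). ∎

### 3.3 A point cannot be predicted from the others

**Lemma 6.** *For each $i\in I$, let $h_i$ be a measurable function of $Y$, $M$, $M'$ and $(x_j)_{j\ne i}$, where the matchings are regarded as sets of pairs of labels. For $0<t\le1$,*
$$
\mathbb E\,\#\{i\in I\text{ on }\Gamma:\ |g_i-h_i|\le t\}\le Cn\big(\ell^{-1/2}+\sigma^{-d}t^{1/(3d)}\big).
$$

*Proof.* Put $r=t^{-1/(3d)}$. Discard $i$ if it lies in $U$, is a partner of the label $0$, has $|x_i-y_i|>r$, or is incident to an edge of $M\cup M'$ longer than $r$. By (5), the expected number discarded is at most $Cn(\ell^{-1/2}+1/r)$.

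For each remaining $i$ on $\Gamma$, the partners $a=M(i)$ and $b=M'(i)$ are distinct, and $x_a,x_b\in B(y_i,2r)$. Condition on $Y$ and $(x_j)_{j\ne i}$. By (S), each such pair $(a,b)$ allows at most one value $h$ of $h_i$. We must therefore bound the volume of
$$
\big\{x\in B(x_a,r):\ \big||x-x_b|-|x-x_a|-h\big|\le t\big\}.
$$

Let $D=|x_a-x_b|\le4r$. On the sphere $|x-x_a|=\rho\le r$ we have $|x-x_b|^2=\rho^2+D^2-2\rho D\cos\theta$, where $\theta$ is the angle at $x_a$. The constraint confines $\cos\theta$ to an interval of length at most $10rt/(\rho D)$. For $d\ge3$, $\cos\theta$ has a bounded density under the uniform law on the sphere. Integrating over $\rho$ bounds the volume by $Ctr^d/D$.

A union bound over $(a,b)$ and the Mecke formula now bound the expected remaining count by
$$
C\sigma^{-d}tr^d\;\mathbb E\sum_{i,a,b\text{ distinct}}\frac{\mathbf 1\{x_a,x_b\in B(y_i,2r)\}}{|x_a-x_b|}\le C\sigma^{-d}\,t\,r^{3d-1}n=C\sigma^{-d}n/r .\qquad∎
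$$

### 3.4 Distinct strands rarely meet

Put $R=(\log\ell)^{1/8}$ and tile space by cubes of side $R$. For each of the at most $Cn/R^d$ tiles that meet $\Lambda$, the labels $i$ with $y_i$ in that tile form a *group* $Q$. The groups depend only on $Y$.

Let $k_Q=\#Q$, and let $R_Q$ be the diameter of $\{x_i:i\in Q\}$. Then $R_Q\le\sqrt dR+2\max_{i\in Q}|\zeta_i|$, and $\mathbb E\max_{i\in Q}|\zeta_i|^{4d}\le CR^d$. Hence
$$
\|k_Q\|_2\le CR^d,\qquad\|R_Q\|_4\le CR.\tag{7}
$$

Call a long vertex $i\in Q$ a *contact* if $Q$ contains a long vertex $i'$ with $\operatorname{dist}_\Gamma(i,i')>m$. The set of contacts is determined by $(Y,M,M')$. By Lemma 5, every contact $i\in Q$ satisfies $W(i)\le R_Q$.

**Proposition 7.** *The expected number of $i\in I$ that are short or are contacts is at most $Cn\sigma^{-d}(\log\ell)^{-1/(12d)}$.*

*Proof.* Put $t=(\log\ell)^{-1/4}$. With this choice, the bound of Lemma 6 has the required size.

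*Short vertices.* At most $m\Delta/t$ vertices lie on short cycles $J$ with $A(J)>t$, and $\mathbb E[m\Delta/t]\le Cn\ell^{-1/6}/t$. For a short vertex $i$ on a cycle $J$, write $A(J)=g_i-h_i$. Here $h_i$ involves only the edges of $J$ not incident to $i$. So Lemma 6 bounds the expected number of short vertices with $0\le A(J)\le t$.

*Blocks of contacts.* Let $K$ be the largest integer with $4^K\le\ell^{1/18}$, so that $K\ge c\log\ell$. List the contacts of each long cycle in cyclic order, choosing the start and direction by a fixed rule on the labels. Cut each list into blocks of $4^K$ consecutive contacts, leaving fewer than $4^K$ unused on each cycle.

A block $v_1,\dots,v_{4^K}$ spans a path in $\Gamma$, and these paths are edge-disjoint. Call the block *good* if its path has $e_1$-weight at most $1$. Call $v_p$ *interior* if $2^K<p\le4^K-2^K$. The number of contacts that are not interior vertices of good blocks is at most
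$$
4^K\#V/m+4^Ke_1(\Gamma)+2^{1-K}\#V .
$$
Lemma 5 and (5) give $\mathbb Ee_1(\Gamma)\le Cn\ell^{-1/9}$. So this quantity has expectation at most $Cn\ell^{-c}$.

*Predicting $g_i$.* For an interior vertex $i=v_p$ of any block, good or not, and for $1\le k\le K$, put
$$
\Psi_k(i)=2^{-k}\sum_{j=1}^{2^k}A\big(\text{subpath from }v_{p-j}\text{ to }v_{p+j}\big).
$$
Each subpath contains both edges at $i$, and the blocks are determined by $(Y,M,M')$. Hence $\Psi_k(i)=g_i-h_i^{(k)}$, with $h_i^{(k)}$ as in Lemma 6. For each $k$, that lemma bounds the expected number of interior vertices with $|\Psi_k(i)|\le t$.

*The predictions are accurate.* Consider a good block. Let $S(p)$ be $A$ of the subpath from $v_1$ to $v_p$, minus a constant chosen so that $S$ vanishes at an index minimizing $W(v_p)$. Lemma 5 gives $|S(p)|\le1+2W(v_p)$. Extend $S$ by zero to $\mathbb Z$. For interior $p$,
$$
\Psi_k(v_p)=2^{-k}\sum_{j=1}^{2^k}\big(S(p+j)-S(p-j)\big).
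$$
The Fourier multiplier of this convolution has modulus
$$
2^{1-k}\Big|\sum_{j=1}^{2^k}\sin j\theta\Big|\le C\min\big(2^k|\theta|,(2^k|\theta|)^{-1}\big),\qquad|\theta|\le\pi .
$$
The sum over $k$ of the squares of these bounds is bounded uniformly in $\theta$. Apply Parseval's identity, sum over good blocks, and use $W(i)\le R_Q$. This gives
$$
\sum_{k=1}^K\ \sum_{i\text{ interior in a good block}}\Psi_k(i)^2\le C\sum_Qk_Q(1+R_Q^2).
$$
The number of interior vertices of good blocks is therefore at most
$$
\frac1K\sum_{k=1}^K\#\{i\text{ interior}:|\Psi_k(i)|\le t\}+\frac{C}{Kt^2}\sum_Qk_Q(1+R_Q^2).
$$
The first term has already been bounded in expectation. By (7), the second has expectation at most $CnR^2/(Kt^2)\le Cn(\log\ell)^{-1/4}$. ∎

## 4. Proof of Theorem 2

Define $\overline G(Y)=\mathbb E[G(X)\mid Y]$. This is a smooth function of the positions $y_i$. It is $C\sigma$-regular, because $G$ is $0$-regular and $\psi$ is $1$-Lipschitz.

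**Proposition 8.** $\displaystyle\ \mathbb E\sum_{i\in I}|\nabla_{y_i}\overline G(Y)|\le Cn\sigma^{-d}(\log\ell)^{-1/(12d)}$.

*Proof.* Let $u_i$ be the unit vector in the direction of $\nabla_{y_i}\overline G(Y)$, or $0$ if this gradient vanishes. These vectors depend only on $Y$.

For a perfect matching $N$ of $V$, let $f_N(z)$ be its length as a function of $z=(z_i)_{i\in I}$. Let $f=\min_Nf_N$, so that $f(z)=F(X)$. For each group $Q$ put
$$
T_Q(N)=\sum_{i\in Q}u_i\cdot\nabla_{z_i}f_N(z).
$$
The gradients exist almost surely. The $i$-th term has modulus at most $1$ and depends on $N$ only through $N(i)$.

Wherever a finite minimum and a function attaining it are both differentiable, their gradients agree. So almost surely $\nabla_{z_i}F(X)=\nabla_{z_i}f_M$ for all $i$, and $\nabla_{z_i}F_\ell(X)=\nabla_{z_i}f_{M'}$ for $i\notin U$. Differentiating under the conditional expectation gives
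$$
\mathbb E\sum_i|\nabla_{y_i}\overline G|\le\mathbb E\sum_Q|T_Q(M)-T_Q(M')|+2\,\mathbb E\#U.\tag{8}
$$

**Step 1: a cheap change has little effect on $T_Q$.** Let $0<s\le1$, and let $u^Q$ equal $u$ on $Q$ and $0$ elsewhere. Call $i\in I$ *exceptional* if $x_i$ is within $s$ of $\partial\Lambda$, or within $\sqrt s$ of another $x_j$ with $j\in V$. For every $N$,
$$
f_N(z\pm su^Q)\le f_N(z)\pm sT_Q(N)+sE_Q,\tag{9}
$$
where $E_Q=2\sqrt s\,k_Q+4\#\{i\in Q\text{ exceptional}\}$.

To see this, consider an edge that meets $Q$. If none of its endpoints in $Q$ is exceptional, then $\psi$ is affine along the displacement. We then use
$$|v+w|\le|v|+\frac{v\cdot w}{|v|}+\frac{|w|^2}{2|v|}$$
with $|v|\ge\sqrt s$ and $|w|\le2s$. For any other edge the error is at most $4s$. This proves (9). Since $X$ is Poisson, $\mathbb E\sum_QE_Q\le C\sqrt s\,n$.

Put $\Theta_Q=2f(z)-f(z+su^Q)-f(z-su^Q)$. Apply (9) to $N$ with one sign and to $M$ with the other, and use $f\le f_N$ and $f\le f_M$. Both choices of sign give, simultaneously for all $N$,
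$$
|T_Q(N)-T_Q(M)|\le\frac{\Theta_Q+\operatorname{len}(N)-\operatorname{len}(M)}{s}+2E_Q.\tag{10}
$$

Let $\varphi(\theta)=\mathbb E[f(z+\theta u^Q)\mid Y]$. Differentiating once on $f$ and once on the Gaussian density gives
$$
\varphi''(\theta)=\sigma^{-1}\,\mathbb E\big[(u^Q\cdot\nabla f)(z+\theta u^Q)\,(u^Q\cdot\zeta)\mid Y\big].
$$
The first factor is bounded by $k_Q$, and the second has conditional variance at most $k_Q$. So $|\varphi''|\le k_Q^{3/2}/\sigma$, and (7) yields
$$
\mathbb E\Theta_Q\le Cs^2R^{3d/2}/\sigma.\tag{11}
$$

**Step 2: switching one strand.** For each group we construct a perfect matching $N_Q$ that nearly agrees with $M'$ on $Q$. If $Q$ has at most one long vertex, or if all its long vertices are contacts, take $N_Q=M$.

Otherwise choose a long vertex $i_Q\in Q$ that is not a contact. All long vertices of $Q$ are within $\Gamma$-distance $m$ of $i_Q$. So they all lie on one path $J_Q\subset\Gamma$ that stays within distance $m$ of $i_Q$ and has distinct endpoints $a,b\in Q$.

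Form $M\triangle J_Q$ and add an edge $\{a,b\}$. In this multigraph $a$ and $b$ have degree $1$ or $3$, and every other vertex has degree $1$. The component of $a$ has at most six vertices, and every other component is a single edge. Replace the component of $a$ by a minimal perfect matching of its vertices, and call the result $N_Q$. By (F1) and Lemma 5,
$$
\operatorname{len}(N_Q)-\operatorname{len}(M)\le A(J_Q)+|x_a-x_b|\le e_0(J_Q)+2R_Q .
$$
The vertices $i_Q$ are distinct, so each edge lies in at most $2m+1$ of the paths $J_Q$. By (5) and (7),
$$
\mathbb E\sum_Q\big(\operatorname{len}(N_Q)-\operatorname{len}(M)\big)\le Cn\big(\ell^{-1/6}+R^{1-d}\big).\tag{12}
$$

In all cases $N_Q(i)=M'(i)$ for every $i\in Q$, except for short vertices, contacts, and at most six others. Therefore
$$
|T_Q(N_Q)-T_Q(M')|\le12+2\,\#\{i\in Q:\ i\text{ is short or a contact}\}.\tag{13}
$$

**Step 3: summation.** Combining (10)–(13) with Proposition 7, we obtain
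$$
\frac1n\,\mathbb E\sum_Q|T_Q(M)-T_Q(M')|\le C\Big(\frac{sR^{d/2}}\sigma+\frac{R^{1-d}+\ell^{-1/6}}s+\sqrt s+R^{-d}+\frac{\sigma^{-d}}{(\log\ell)^{1/(12d)}}\Big).
$$
Take $s=R^{-(3d-2)/4}$. Because $d\ge3$,
$$sR^{d/2}=R^{1-d}/s=R^{-(d-2)/4}\le(\log\ell)^{-1/32}.$$
Every term is now bounded by a constant times the last one. Together with (8) and (5), this proves the proposition. ∎

To prove Theorem 2, take $\sigma=(\log\ell)^{-1/(24d^2)}$. By Proposition 8 and the Mecke formula, Lemma 4 applies to $\overline G$ with $\kappa=C\sigma$ and $\varepsilon=C(\log\ell)^{-1/(24d)}$. Hence $\operatorname{Var}\overline G(Y)\le Cn(\log\ell)^{-c}$.

The Gaussian Poincaré inequality gives $\operatorname{Var}(G(X)\mid Y)\le4\sigma^2\#I$. Therefore
$$
\operatorname{Var}G(X)\le4\sigma^2n+\operatorname{Var}\overline G(Y)\le Cn(\log\ell)^{-c}.\qquad∎
$$

## 5. Proof of Theorem 1

It suffices to treat large $n$.

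### 5.1 The limiting variance

Let $\Sigma_L$ be the covariance matrix of $n^{-1/2}(F(\eta),\#\eta)$, and let $S_\ell$ be that of $n^{-1/2}(F_\ell(\eta),\#\eta)$. By independence of the cubes, $S_\ell$ does not depend on $L$. It is continuous in $\ell$: after rescaling to the unit cube, the moments involved are convergent Poisson series in the intensity $\ell^d$. Both matrices are bounded, by (3). So Theorem 2 gives
$$
\|\Sigma_L-S_\ell\|\le C(\log\ell)^{-c}\qquad\text{whenever }L/\ell\in\mathbb N.\tag{14}
$$

Fix $\ell$ and apply (14) with side length $L/\lfloor L/\ell\rfloor$, which tends to $\ell$ as $L\to\infty$. This gives $\limsup_L\|\Sigma_L-S_\ell\|\le C(\log\ell)^{-c}$. Hence $\Sigma_L$ is Cauchy and has a limit $\Sigma$. Using (14) also with $\ell=L$, we obtain
$$
\Sigma=\begin{pmatrix}v&\alpha\\ \alpha&1\end{pmatrix},\qquad\|S_\ell-\Sigma\|\le C(\log\ell)^{-c},\qquad\|\Sigma_L-\Sigma\|\le C(\log L)^{-c}.\tag{15}
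$$

Let $p(n)=\mathbb EF(\eta)/L$, the mean cost in the unit cube at intensity $n$. Differentiating its Poisson series gives $p'(n)=n^{-1/d}(\Sigma_L)_{12}$. Since $p(n)\sim\beta n^{1-1/d}$, it follows that $\alpha=(1-1/d)\beta>0$.

Define $\tau^2=v-\alpha^2=\lim n^{-1}\operatorname{Var}(F(\eta)-\alpha\#\eta)$. We show that it is positive. Let $r=\alpha/2$, and let $\omega_r$ be the volume of a ball of radius $r$. Let $\Xi$ be the double Wiener–Itô integral of $\mathbf 1\{|x-z|\le r\}$ over $\Lambda^2$. By the chaos expansion [LP2], $\Xi$ is uncorrelated with $\#\eta$, has variance at most $2\omega_rn$, and satisfies
$$
\operatorname{Cov}(F(\eta),\Xi)=\iint_{|x-z|\le r}\mathbb E\,D_xD_zF(\eta)\,dx\,dz .
$$

Since $F$ is $1$-Lipschitz in each point and unchanged by a double point,
$$|D_xD_zF+2D_xF|\le2|x-z|.$$
Moreover $|\mathbb ED_xF(\eta)|\le C$ by (2), and
$$\int_\Lambda\mathbb ED_xF(\eta)\,dx=\operatorname{Cov}(F(\eta),\#\eta)=(\alpha+o(1))n.$$
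Hence $\operatorname{Cov}(F(\eta),\Xi)\le-(\alpha+o(1))\omega_rn$. Cauchy–Schwarz now gives $\tau^2\ge\alpha^2\omega_r/2>0$.

### 5.2 Poisson samples

Take $\ell=L/\lceil\sqrt L\rceil$. Then $\log\ell\ge c\log n$, and there are $q\ge\sqrt n$ cubes. By (3), applied in a single cube, each centred summand of $F_\ell(\eta)$ has $L^4$-norm at most $C\ell^{d/2}$. The classical Berry–Esseen theorem and (15) give
$$
d_K\big(n^{-1/2}(F_\ell(\eta)-\mathbb EF_\ell(\eta)),\sqrt v\,\mathcal N\big)\le C(\log n)^{-c}.
$$
By Chebyshev's inequality, a perturbation of $L^2$-norm $\varepsilon$ increases the Kolmogorov distance to a fixed nondegenerate normal law by at most $C\varepsilon^{2/3}$. Theorem 2 and (15) therefore prove the Poisson case.

### 5.3 Fixed sample size

Let $n$ be an integer, and keep $\ell$ and $q$ as above. Let $\mathbb P_n=\mathbb P(\,\cdot\mid\#\eta=n)$, under which $\eta$ consists of $n$ independent uniform points. On the history up to time $1-\delta$, the measure $\mathbb P_n$ has density
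$$
\rho_\delta=\frac{\pi_{\delta n}(n-\#\eta_{1-\delta})}{\pi_n(n)},
$$
where $\pi_\mu$ is the Poisson mass function with mean $\mu$. These densities form a martingale as $\delta$ decreases. They satisfy $\rho_\delta\le C\min(\delta^{-1/2},\sqrt n)$.

For $\mu\ge1$, Cauchy–Schwarz with weights $1+(j-\mu)^2/\mu$ gives $\sum_j\sqrt{\pi_\mu(j)}\le C\mu^{1/4}$. For $\delta\le1/2$, each value of $\#\eta_{1-\delta}$ has probability at most $Cn^{-1/2}$. Consequently
$$\mathbb E\sqrt{\rho_\delta}\le C\delta^{1/4}\qquad(1/n\le\delta\le1/2).$$

Put $\Phi_\delta=P_\delta F(\eta_{1-\delta})$, so that $\Phi_0=F(\eta)$. For $\delta$ in the range above, let $\delta'=\delta/2$ if $\delta>2/n$, and $\delta'=0$ otherwise. By (3) and conditional Cauchy–Schwarz,
$$
\mathbb E\big[\rho_{\delta'}(\Phi_{\delta'}-\Phi_\delta)^2\big]\le Cn\delta^{1/3}\,\mathbb E\sqrt{\mathbb E[\rho_{\delta'}^2\mid\eta_{1-\delta}]}\le Cn\delta^{1/3}\delta^{-1/4}\,\mathbb E\sqrt{\rho_\delta}\le Cn\delta^{1/3}.
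$$
Summing the norms along $\delta,\delta/2,\dots,0$ yields
$$
\|F(\eta)-\Phi_\delta\|_{L^2(\mathbb P_n)}\le C\sqrt n\,\delta^{1/6}.\tag{16}
$$

By Theorem 2, we can fix $\delta=(\log n)^{-c_0}$ with $c_0>0$ so small that $\operatorname{Var}G(\eta)\le Cn\delta^2$. Let $\mathbb P'=\rho_\delta\mathbb P$. Under $\mathbb P'$, the process $\eta_{1-\delta}$ has the same law as under $\mathbb P_n$, and the remaining points form an independent Poisson process. In particular, $\#\eta$ has mean $n$ and variance at most $2\delta n$ under $\mathbb P'$. Set
$$
\widetilde F=n^{-1/2}\big(F_\ell(\eta)-\mathbb EF_\ell(\eta)-(S_\ell)_{12}(\#\eta-n)\big),
$$
where $\mathbb E$ still denotes the Poisson expectation. By (3) and the bound $\rho_\delta\le C\delta^{-1/2}$,
$$
\big\|n^{-1/2}(\Phi_\delta-\mathbb EF(\eta))-\widetilde F\big\|_{L^2(\mathbb P')}\le C\big(\delta^{1/6}+\delta^{3/4}+\delta^{1/2}\big).\tag{17}
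$$

It remains to find the law of $\widetilde F$ under $\mathbb P'$. Under $\mathbb P$, the pair $(\widetilde F,\#\eta_{1-\delta})$ is a sum of $q$ i.i.d. vectors. Its coordinates are uncorrelated, because $\widetilde F$ is uncorrelated with $\#\eta$ and $\mathbb E[\#\eta_{1-\delta}\mid\eta]=(1-\delta)\#\eta$. By (15), $\widetilde F$ has variance $\tau_\ell^2=\tau^2+O((\log n)^{-c})$. The standardized summands have bounded fourth moments.

The bivariate Berry–Esseen theorem for convex sets [Be] now gives, for all real $t$ and all intervals $J$,
$$
\big|\mathbb P(\widetilde F\le t,\ \#\eta_{1-\delta}\in J)-\mathbb P(\tau_\ell\mathcal N\le t)\,\mathbb P(\#\eta_{1-\delta}\in J)\big|\le Cq^{-1/2}.
$$
The density $\rho_\delta$ is a unimodal function of $\#\eta_{1-\delta}$, so its superlevel sets are intervals. Integrating over the levels gives
$$
\sup_t\big|\mathbb P'(\widetilde F\le t)-\mathbb P(\tau_\ell\mathcal N\le t)\big|\le C(\delta q)^{-1/2}.
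$$
The fourth moment of $\widetilde F$ under $\mathbb P'$ is at most $C\delta^{-1/2}$. By truncation, its first two moments under $\mathbb P'$ are therefore within $Cn^{-c}$ of $0$ and $\tau_\ell^2$.

Finally, $\Phi_\delta$ has the same law under $\mathbb P'$ and $\mathbb P_n$. So (16) and (17) transfer these estimates to $n^{-1/2}(F(\eta)-\mathbb EF(\eta))$ under $\mathbb P_n$. Up to errors $C(\log n)^{-c}$, this variable has mean $0$, variance $\tau^2$, and the distribution function of $\tau\mathcal N$. Standardizing and rescaling to the unit cube proves Theorem 1. ∎
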